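\documentclass[oneside,leqno,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Dimension of entropy dissipation]
{The dimension of entropy dissipation in\\ scalar conservation laws}
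\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entropy dissipation of a bounded entropy solution has
codimension one, in every space dimension $d$, when the flux is smooth
and genuinely nonlinear in the sense of Lions, Perthame and Tadmor.
A space--time ball of radius $r$ around a typical point of dissipation
has mass $r^d$, up to a factor $\exp(C(\log\log\frac1r)^2)$. This
establishes the concentration conjecture at the level of dimensions.
Without any nondegeneracy, and in the presence of multiplicative noise,
the dissipation is almost surely singular with respect to Lebesgue
measure. Both results are sharp. For $d=2$ and a smooth flux that is only
qualitatively nondegenerate, the dissipation can have full dimension.
Under the quantitative condition, it can have dimension arbitrarily close
to full if the flux has finitely many derivatives.
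\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the entropy dissipation of bounded solutions of
\begin{equation}\label{eq:spde}
 du+\diver_x f(u)\,dt=\sum_{i\geq1}b_i(t,x,u)\,dW_i(t),
 \qquad (t,x)\in(0,T)\times\R^d,
\end{equation}
including the deterministic case $b_i=0$. The dissipation is a
nonnegative measure $\mu$ on space--time. If $u$ has bounded variation,
then $\mu$ lives on the shock surfaces. We determine how large a set
$\mu$ can occupy when $u$ is merely bounded.

Our main result treats the deterministic equation with a smooth flux
satisfying the usual power-type nondegeneracy condition. In every
dimension $d$, for $\mu$-almost every $z=(t,x)$ and all small $r$,
\begin{equation}\label{eq:main}
 r^d\exp\Bigl(-C_0\bigl(\log\log\tfrac1r\bigr)^2\Bigr)
 \leq\mu(B_r(z))\leq Cr^d .
\end{equation}
Thus $\mu$ has the dimension of a hypersurface. For an arbitrary $C^2$
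flux and multiplicative noise we show that $\mu$ is almost surely
singular. Examples with $d=2$ show that the assumptions on the flux in
the first result cannot be relaxed to the other standard ones, and that
the second result cannot be improved to a bound on the dimension.

Strong traces of bounded entropy solutions were obtained by Vasseur
\cite{Vas} and, without nondegeneracy, by Panov \cite{Pan05,Pan07}.
Erceg, Karlsen, Konatar and Mitrovi\'c \cite{EKKM} recently proved the
existence of strong initial traces for \eqref{eq:spde}. We work in their
class of solutions, which carries no initial datum. Traces describe a
solution along a given hypersurface. They leave open how much of the
dissipation takes place away from all hypersurfaces.

De Lellis, Otto and Westdickenberg \cite{DOW} proved, for nondegenerate
fluxes, that the set $\mathbf J$ where $\mu$ has positive upper
$d$-density is rectifiable and that $u$ has strong traces on it. The
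\emph{concentration conjecture} asserts that $\mu$ is carried by
$\mathbf J$; see \cite{DOW,DR,COW,Sil} and the recent account in
\cite{AMT}. It holds for $BV$ solutions by Vol'pert's chain rule
\cite{Vol}. For $d=1$ it is due to De Lellis--Rivi\`ere \cite{DR} and
Bianchini--Marconi \cite{BM}, with extensions to signed entropy
productions in \cite{Mar,AMT}. For $d\geq2$, continuous entropy solutions
do not dissipate \cite{BBM,Sil}, and Silvestre \cite{Sil} proved that
$\mu$ vanishes outside the closure of $\mathbf J$. Since $\mathbf J$ can
be dense \cite{GJ}, this does not bound the size of the dissipation. We
know of no earlier upper bound for the dimension of $\mu$ when $d\geq2$,
nor of a result excluding an absolutely continuous part.

The proofs start from Perthame's kinetic proof of uniqueness \cite{Per}
and its stochastic version by Debussche--Vovelle \cite{DV}. That
computation contains a nonnegative term, the product of the mollified
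kinetic measure with the mollified graph of $u$. We keep this term. It
shows that near a point where entropy is dissipated at the level $v$, the
solution rarely takes values close to $v$. A variant of the computation
shows that it does take values on both sides of $v$. Hence the local
range of $u$ has a gap around $v$.

On a gap, the dissipation depends on the level almost as an affine
function of $(v,f(v))$. For a smooth nondegenerate flux such functions
behave like polynomials of degree $d+1$. We deduce that little of a gap
is lost in passing from the scale $h$ to the scale $h^{1+\theta}$. Only
about $\log\log\frac1r$ such steps are needed to reach the scale $r$, so
gaps shrink more slowly than any power of $r$. A gap with values on both
sides forces the lower bound in \eqref{eq:main}. The whole argument takes
place on thin parallelepipeds adapted to the flux, using the anisotropic
scaling of \cite[Section~3]{Sil}.

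We do not remove the subpolynomial factor in \eqref{eq:main}, and so we
do not prove rectifiability of $\mu$. Nor do we prove \eqref{eq:main} in
the presence of noise.

Section~\ref{sec:frame} gives the definitions and the theorems.
Section~\ref{sec:moll} derives the two basic estimates, and
Section~\ref{sec:gaps} uses them to prove \eqref{eq:main}.
Section~\ref{sec:stoch} treats the stochastic equation.
Sections~\ref{sec:flux} and~\ref{sec:sol} construct the fluxes and the
solutions of the examples.

\section{Kinetic framework and main results}\label{sec:frame}

\subsection{Kinetic solutions}

Fix a filtered probability space satisfying the usual conditions, and
independent Wiener processes $W_i$ on it. Put $G^2=\sum_i b_i^2$.

\begin{assumption}\label{ass:coeff}
The flux belongs to $C^2(\R;\R^d)$. The $b_i$ are Borel functions, and on
every bounded set
\[
 G^2\leq C,\qquad
 \sum_i|b_i(t,x,v)-b_i(t,y,w)|^2\leq C\bigl(|x-y|^2+|v-w|^2\bigr).
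\]
\end{assumption}

\begin{definition}[Bounded kinetic solution, \cite{DV,EKKM}]
\label{def:sol}
Let $u$ be predictable with $|u|\leq R$, and put $\chi=\1_{\{v<u\}}$. We
call $u$ a bounded kinetic solution if there is an adapted random Radon
measure $m\geq0$ on $(0,T)\times\R^d\times[-R,R]$, with finite expected
mass on compact sets, such that
\begin{equation}\label{eq:kin-stoch}
 \partial_t\chi+f'(v)\cdot\nabla_x\chi
 =\sum_i b_i\,\delta_{v=u}\dot W_i
 +\partial_v\bigl(m-\tfrac12G^2\delta_{v=u}\bigr).
\end{equation}
The equation is to hold almost surely against each test function, with
It\^o integrals. The \emph{dissipation measure} $\mu$ is the projection
of $m$ onto the variables $(t,x)$.
\end{definition}

Write $n=d+1$, $z=(t,x)$, $A(v)=(v,f(v))$ and $a=A'$. When $b_i=0$,
kinetic solutions are the entropy solutions of Kruzhkov
\cite{Kru,LPT}, and
\begin{equation}\label{eq:kin}
 a(v)\cdot\nabla_z\chi=\partial_v m,\qquad
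 \mu=-\diver_z\int_0^{u}v\,a(v)\,dv .
\end{equation}
Testing the second identity with a cutoff gives, locally and for every
$c\in[-R,R]$,
\begin{equation}\label{eq:upper}
 \mu(B_r(z))\leq \frac Cr\int_{B_{2r}(z)}|u-c|\leq Cr^d .
\end{equation}

\subsection{The theorems}

Let $\mathcal I$ be a compact interval containing the range of $u$. The
qualitative nondegeneracy condition used in \cite{DOW} is
\begin{equation}\label{eq:N0}
 \bigl|\{v\in\mathcal I:\xi\cdot a(v)=0\}\bigr|=0
 \qquad\text{for all }\xi\in\mathbb S^{d}.
\end{equation}
The quantitative condition of \cite{LPT,Sil} asks that, for some
$\alpha>0$,
\begin{equation}\label{eq:LPT}
 \bigl|\{v\in\mathcal I:|\xi\cdot a(v)|\leq\delta\}\bigr|
 \leq C\delta^\alpha
 \qquad\text{for all }\xi\in\mathbb S^{d},\ \delta>0 .
\end{equation}
The two conditions are equivalent for analytic fluxes. They hold for the
Burgers flux $(v^2/2,\dots,v^{d+1}/(d+1))$.

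\begin{theorem}[Codimension one]\label{thm:main}
Let $d\geq1$ and $b_i=0$, and let $f\in C^\infty$ satisfy
\eqref{eq:LPT}. There is $C_0=C_0(d,\alpha)$ such that, for every entropy
solution with values in $\mathcal I$, the bounds \eqref{eq:main} hold for
$\mu$-almost every $z$ and all $r<r_0(z)$. In particular,
\[
 \lim_{r\downarrow0}\frac{\log\mu(B_r(z))}{\log r}=d
 \qquad\text{for $\mu$-almost every }z,
\]
and $\mu$ is carried by a set of Hausdorff and packing dimension at most
$d$.
\end{theorem}

By \eqref{eq:upper}, it follows that no entropy is dissipated on the set
of points at which $u$ is H\"older continuous, however small the
exponent.

\begin{theorem}[Singularity]\label{thm:sing}
Under Assumption~\ref{ass:coeff}, the dissipation measure of every
bounded kinetic solution of \eqref{eq:spde} is almost surely singular
with respect to Lebesgue measure on $(0,T)\times\R^d$.
\end{theorem}

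\begin{theorem}[Sharpness]\label{thm:sharp}
Let $d=2$, $b_i=0$, $T=1$ and $\mathcal I=[0,1]$.
\begin{enumerate}
\item[(i)] There are $f\in C^\infty$ satisfying \eqref{eq:N0}, an entropy
solution with values in $\mathcal I$, and a measure
$0\neq\mu_*\leq\mu$ such that
\begin{equation}\label{eq:frost}
 \mu_*(B_r(z))\leq C_s r^s\qquad\text{for all $z$ and $0<r<1$}
\end{equation}
for every $s<3$.
\item[(ii)] Given an integer $p\geq2$ and $s<3$, there are $f\in C^p$
satisfying \eqref{eq:LPT}, an entropy solution with values in
$\mathcal I$, and a measure $0\neq\mu_*\leq\mu$ such that
\eqref{eq:frost} holds.
\end{enumerate}
\end{theorem}

\section{Two estimates for the mollified solution}\label{sec:moll}

In this section and the next we assume the hypotheses of
Theorem~\ref{thm:main}. Fix open sets
$U\Subset U'\Subset(0,T)\times\R^d$ and a smooth compactly supported
$\varphi\geq0$ with $\varphi=1$ on $U'$. By the regularizing effect of
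\cite{LPT}, we have $u\in W^{\gamma,1}_{\mathrm{loc}}$ in space--time for
some $\gamma=\gamma(\alpha)\in(0,1)$. Hence, for small $y\in\R^n$,
\begin{equation}\label{eq:reg}
 \|u(\cdot+y)-u\|_{L^1}\leq C|y|^\gamma
 \qquad\text{on a neighborhood of }\supp\varphi .
\end{equation}

Let $\rho$ be a smooth probability density on $\R^n$, supported in
$B_{C_1h}(0)$ with $h$ small. Convolving in $z$ only, put
\[
 F=\rho*\chi,\qquad M=\rho*m,\qquad \nu_z=-\partial_vF(z,\cdot).
\]
The probability measure $\nu_z$ is the distribution of the values of $u$
near $z$. Since $\partial_vM=a\cdot\nabla F$ is bounded, $M$ is a
Lipschitz function of $v$. It is important that the constants below
depend on $C_1$ but not on the shape of $\rho$.

\begin{lemma}[Avoidance and two phases]\label{lem:moll}
For every level $k$ and every $\eps>0$,
\begin{gather}
 \int\varphi\,M(z,k)\,dz\leq C,\label{eq:mass}\\
 \int\varphi\int M(z,v)\,d\nu_z(v)\,dz\leq Ch^\gamma,\label{eq:avoid}\\
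 \int_{\{F(\cdot,k)\notin[\eps,1-\eps]\}}\varphi\,M(z,k)\,dz
 \leq C\bigl(\eps+h^\gamma/\eps\bigr).\label{eq:phases}
\end{gather}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:mass} equals
$-\iint_{\min\mathcal I<v<k}F\,a\cdot\nabla\varphi$, which is bounded.

Let $\beta\in C^2([0,1])$ vanish at $0$ and $1$. Then
$a\cdot\nabla\beta(F)=\beta'(F)\partial_vM$. Multiply by $\varphi$ and
integrate over $v\leq k$. Since $M$ is continuous and $\beta'(F)$ has
bounded variation in $v$, we obtain
\begin{equation}\label{eq:beta}
 \int\varphi\,(\beta'(F)M)(z,k)\,dz
 =\int\varphi\int_{(-\infty,k]}M\,d_v[\beta'(F)]\,dz
 -\iint_{v<k}\beta(F)\,a\cdot\nabla\varphi .
\end{equation}
Moreover,
\[
 \int F(1-F)\,dv=\frac12\iint|u(z-y)-u(z-y')|\rho(y)\rho(y')\,dy\,dy'.
\]
By \eqref{eq:reg}, the integral of this expression over $\supp\varphi$ is
at most $Ch^\gamma$. Taking $\beta(s)=s(1-s)$ and $k>\max\mathcal I$ in
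\eqref{eq:beta} gives \eqref{eq:avoid}, because then
$d_v[\beta'(F)]=2\nu_z$.

For general $\beta$ we have
$|d_v[\beta'(F)]|\leq\|\beta''\|_\infty\nu_z$ and
$|\beta(s)|\leq\|\beta''\|_\infty s(1-s)$. So the right side of
\eqref{eq:beta} is at most $C\|\beta''\|_\infty h^\gamma$. In view of
\eqref{eq:mass}, it suffices to prove \eqref{eq:phases} for $\eps<1/4$.
Choose $\vartheta\geq0$ equal to $1$ outside $[\eps,1-\eps]$, with
$\int_0^1\vartheta\leq4\eps$ and $|\vartheta'|\leq2/\eps$. Take
$\beta'=\vartheta-\int_0^1\vartheta$ and use \eqref{eq:mass}.
\end{proof}

Letting $h\to0$ in \eqref{eq:mass} gives, for every interval $J$,
\begin{equation}\label{eq:marg}
 m(U'\times J)\leq C|J| .
\end{equation}

We now discretize these estimates. Let $L$ be an invertible matrix with
$\|L\|\leq C$. An \emph{$L$-cube of side $h$} is the image under $L$ of a
half-open dyadic cube of side $h$. Its concentric dilates are denoted by
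$2q$ and $7q$. Let $\phi_q$ be a smooth cutoff with
$\1_q\leq\phi_q\leq\1_{2q}$ and $|L^{\top}\nabla\phi_q|\leq C/h$. Let
$m_q(v)$ be the density of the $v$-marginal of $\phi_qm$, so that
\begin{equation}\label{eq:mq}
 m_q'(v)=-\int\chi(z,v)\,a(v)\cdot\nabla\phi_q\,dz .
\end{equation}
Put $\nu_q(J)=|\{u\in J\}\cap7q|/|q|$. We say that $q$ is
\emph{$\eps$-mixed at the level $v$} if $\{u>v\}$ occupies a fraction of
$7q$ between $\eps$ and $1-\eps$. Sums over $q$ run over the $L$-cubes of
side $h$ that meet $U$.

\begin{corollary}[Estimates on cubes]\label{cor:cubes}
For small $h$, uniformly in $L$ and $v$,
\begin{equation}\label{eq:cubes}
 \sum_q\int m_q\,d\nu_q\leq Ch^\gamma,\qquad
 \sum_{q\text{ not $\eps$-mixed at }v}m_q(v)
 \leq C\bigl(\eps+h^\gamma/\eps\bigr).
\end{equation}
\end{corollary}

\begin{proof}
Fix a smooth probability density that is positive on $[-2,2]^n$ and
supported in $[-3,3]^n$. Let $\rho$ be its image under $2hL$. For
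$z\in q$ we have $m_q\leq C|q|M(z,\cdot)$ and $\nu_q\leq C\nu_z$, so
\eqref{eq:avoid} gives the first bound.

For the second bound, let $\rho$ be the image under $hL$. Again
$m_q\leq C|q|M(z,\cdot)$ for $z\in q$, and now $\rho(z-\cdot)$ is
supported in the closure of $7q$. If $q$ is not $\eps$-mixed at $v$, then
$F(z,v)\notin[C\eps,1-C\eps]$ for all $z\in q$. Apply \eqref{eq:phases}.
\end{proof}

\section{Persistence of gaps and the density bound}\label{sec:gaps}

\subsection{Cubes adapted to the flux}

By \eqref{eq:LPT}, no function $\xi\cdot a$ with $\xi\neq0$ vanishes to
infinite order at a point of $\mathcal I$. At any given point we can
therefore choose a basis of these functions with distinct finite orders
of vanishing. Their Wronskian vanishes to finite order there. Hence
$\det(a,a',\dots,a^{(n-1)})$ has finitely many zeros in $\mathcal I$. Fix
a compact dyadic interval $I_*\subset\mathcal I$ containing none of them.

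For an interval $I\subset I_*$ of length $\ell_0$ with left endpoint
$v_0$, let $L=L_I$ be the matrix with columns
$\ell_0^{\,k}a^{(k)}(v_0)$, $0\leq k\leq n-1$. Put $\tilde a=L^{-1}a$.
The constants in the next two lemmas do not depend on $I$ or $\ell_0$.

\begin{lemma}[Polynomial behavior]\label{lem:poly}
Let $\ell_0$ be small, let $J\subset I$ be an interval, and put
$\kappa=|J|/\ell_0$. Then $|\tilde a|+\ell_0|\tilde a'|\leq C$ on $I$.
For all $N\in\R^n$ and every function $P=\mathrm{const}+N\cdot A$,
\begin{equation}\label{eq:poly}
 \frac1{|J|}\int_J|N\cdot\tilde a|\geq c\kappa^{n}|N|,\qquad
 \sup_J|P'|\leq\frac C{|J|^2}\int_J|P| .
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ solve a homogeneous linear differential equation
$g^{(r)}=\sum_{k<r}c_kg^{(k)}$ with bounded coefficients on $I_*$. After
$J$ is rescaled to unit length, the coefficients are $O(|J|)$. So $g$
differs from its Taylor polynomial of degree $r-1$ by a relative error
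$O(|J|)$ in $C^{r-1}$. All norms on polynomials of this degree are
equivalent. Hence, for short $J$ and every $v\in J$,
\begin{equation}\label{eq:equiv}
 \max_{k<r}|J|^k|g^{(k)}(v)|\asymp\frac1{|J|}\int_J|g| .
\end{equation}
On $I_*$ the vector $a^{(n)}$ is a combination of $a,\dots,a^{(n-1)}$
with bounded coefficients. Thus \eqref{eq:equiv} applies to $P$ with
$r=n+1$, which gives the second bound in \eqref{eq:poly}.

It also applies to $g=N\cdot\tilde a$ with $r=n$. By the definition of
$L$, we have $\ell_0^{\,k}g^{(k)}(v_0)=N_{k+1}$. Using \eqref{eq:equiv}
on $I$, we find that $\max_{k<n}\ell_0^{\,k}|g^{(k)}(v)|\asymp|N|$ for
all $v\in I$. This bounds $\tilde a$ and $\tilde a'$. Using
\eqref{eq:equiv} on $J$ then gives the first bound in \eqref{eq:poly}.
\end{proof}

From now on, cubes are $L_I$-cubes. For $v\in I$ we have
$|a(v)\cdot\nabla\phi_q|\leq C/h$.

\subsection{Dissipation on a gap}

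The next lemma shows that a gap with values on both sides forces
dissipation, and that this dissipation varies slowly with the level.

\begin{lemma}[A gap between two phases]\label{lem:gap}
There is $c_0>0$ with the following property. Let $q$ be a cube of side
$h$, let $J\subset I$ be an interval, and put $\kappa=|J|/\ell_0$.
Suppose that $q$ is $\eps$-mixed at some level $v_*\in J$ and that
\begin{equation}\label{eq:small}
 \nu_q(J)^{1/2}\leq c_0\,\eps\kappa^{2n}.
\end{equation}
Then
\begin{gather}
 m(7q\times J)\geq c\,\eps\kappa^{2n}|J|^2|q|/h,\label{eq:dens}\\
 \operatorname*{ess\,sup}_J|m_q'|\leq C|J|^{-2}\,m(7q\times J).
 \label{eq:lip}
\end{gather}
\end{lemma}

\begin{proof}
Put $E=\{u>v_*\}$. For $v\in J$, the functions $\chi(\cdot,v)$ and $\1_E$
differ only on $\{u\in J\}$.

Choose $w\in C_c^\infty(\operatorname{int}J)$ with $0\leq w\leq1/|J|$,
with $w=1/|J|$ on the middle half of $J$, and with $|w'|\leq C|J|^{-2}$.
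By Lemma~\ref{lem:poly}, the matrix
$\mathsf G=\int w\,\tilde a\otimes\tilde a$ satisfies
$\mathsf G\geq c\kappa^{2n}$. Hence $\psi=w\,\mathsf G^{-1}\tilde a$
satisfies
\[
 \int\psi\otimes\tilde a\,dv=\mathrm{Id},\qquad
 \|\psi\|_{L^1}\leq C\kappa^{-2n},\qquad
 \|\psi'\|_\infty\leq C\kappa^{-2n}|J|^{-2}.
\]
In the coordinates $y=L^{-1}z$, the set $7q$ is a true cube. Bogovskii's
theorem \cite[Section~III.3]{Gal} provides a field
$X\in W_0^{1,2n}(7q;\R^n)$ such that
\[
 \diver_yX=\1_E-\frac{|E\cap7q|}{|7q|},\qquad
 \int_{7q}|\nabla_yX|^{2n}\,dz\leq C|q| .
\]
By Morrey's inequality, $X$ is continuous and $|X|\leq Ch$. By
approximation we may test \eqref{eq:kin} with $\psi(v)\cdot X(z)$:
\[
 \iint\chi\;\tilde a\cdot\nabla_y(\psi\cdot X)\,dv\,dz
 =\int\psi'\cdot X\,dm .
\]
If $\chi$ is replaced by $\1_E$, the left side becomes
$\int_E\diver_yX\geq\eps|q|$. By the Cauchy--Schwarz inequality, the
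replacement changes it by at most $C\kappa^{-2n}\nu_q(J)^{1/2}|q|$. This
is at most $\eps|q|/2$ if $c_0$ is small. The right side is at most
$Ch\kappa^{-2n}|J|^{-2}m(7q\times J)$. This proves \eqref{eq:dens}.

Next put $N=-\int_E\nabla\phi_q$ and
$P(v)=m_q(v_*)+N\cdot(A(v)-A(v_*))$. By \eqref{eq:mq},
\[
 |m_q'-P'|\leq e:=C\nu_q(J)|q|/h\qquad\text{on }J .
\]
Thus $\int_J|P|\leq m(7q\times J)+e|J|^2$. The second bound in
\eqref{eq:poly} gives
\[
 |m_q'|\leq C|J|^{-2}m(7q\times J)+Ce .
\]
By \eqref{eq:small} and \eqref{eq:dens}, the last term is bounded by a
multiple of the preceding one.
\end{proof}

\subsection{The induction on scales}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is \eqref{eq:upper}. For the lower bound put
$\theta=\gamma/(8n)$. Choose a large integer $j_0$, then a large integer
$k_0$, and define
\[
 k_{j+1}=\lceil(1+\theta)k_j\rceil,\qquad
 \ell_0=4^{-k_0},\qquad \ell_{j+1}=2^{-j-j_0}\ell_j,\qquad
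 \kappa_j=\ell_j/\ell_0 .
\]
We have $k_j\geq(1+\theta)^jk_0$ and $\kappa_j\geq2^{-j(j+j_0)}$. So, if
$k_0$ is large enough in terms of $j_0$, then for all $j\geq0$
\begin{equation}\label{eq:param}
 2^{n(k_{j+1}-k_j)}\,2^{-\gamma k_j/2}\leq2^{-\gamma k_j/4},\qquad
 2^{-\gamma k_j/8}\leq c_0\,k_{j+1}^{-2}\kappa_j^{2n}.
\end{equation}
Fix a dyadic interval $I\subset I_*$ of length $\ell_0$, and use
$L_I$-cubes. The constants $C$ below do not depend on $I$, $j_0$ or
$k_0$.

Let $\mathcal N$ be the set of $(z,v)\in U\times I$ such that, for some
$k\geq k_0$, the cube of side $2^{-k}$ containing $z$ is not
$k^{-2}$-mixed at $v$. By \eqref{eq:cubes},
\begin{equation}\label{eq:N}
 m(\mathcal N)\leq C\ell_0\sum_{k\geq k_0}
 \bigl(k^{-2}+k^22^{-\gamma k}\bigr)\leq C\ell_0/k_0 .
\end{equation}

A \emph{cell of generation $j$} is a product $q\times J$, where $q$ is a
cube of side $2^{-k_j}$ meeting $U$ and $J\subset I$ is a half-open
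dyadic interval of length $\ell_j$. Call it a \emph{gap} if
$\nu_q(J)\leq2^{-\gamma k_j/2}$. Let $\mathcal G_j$ be the set of points
of $U\times I$ that lie in a gap of generation $j$. We shall use the
following observation repeatedly.

\smallskip
\noindent$(*)$ \emph{Let $(z,v)\in\mathcal G_j\setminus\mathcal N$ and
$k_j\leq k\leq k_{j+1}$. Let $q\ni z$ be the cube of side $2^{-k}$ and
$J\ni v$ the dyadic interval of length $\ell_j$. Then
Lemma~\ref{lem:gap} applies to $q$ and $J$ with $\eps=k^{-2}$.}
\smallskip

Indeed, if $Q\supset q$ is the cube of side $2^{-k_j}$, then
$7q\subset7Q$ and $\nu_q(J)\leq\nu_Q(J)|Q|/|q|$. Hence \eqref{eq:small}
follows from \eqref{eq:param}.

Call a cell \emph{balanced} if $\sup_Jm_q\leq2\inf_Jm_q$. An unbalanced
cell satisfies
\begin{equation}\label{eq:unbal}
 m(q\times J)\leq|J|\sup_Jm_q\leq2|J|^2\|m_q'\|_{L^\infty(J)} .
\end{equation}
A balanced cell of generation $j$ that is not a gap satisfies
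\[
 m(q\times J)\leq2\ell_j\,2^{\gamma k_j/2}\int_Jm_q\,d\nu_q .
\]
By the first bound in \eqref{eq:cubes}, the cells of this last kind have
total mass at most $C\ell_02^{-\gamma k_j/2}$.

\emph{The first generation.}
By \eqref{eq:mq}, we have $|m_q'|\leq C2^{k_0}|q|$ on $I$ for cubes of
side $2^{-k_0}$. By \eqref{eq:unbal}, the unbalanced cells of generation
$0$ have total mass at most $C\ell_0^22^{k_0}=C\ell_02^{-k_0}$. Therefore
\begin{equation}\label{eq:base}
 m\bigl((U\times I)\setminus\mathcal G_0\bigr)
 \leq C\ell_0\,2^{-\gamma k_0/2}.
\end{equation}

\emph{From one generation to the next.}
Let $q$ have side $2^{-k_{j+1}}$, let $J$ be dyadic of length $\ell_j$,
and suppose that $q\times J$ meets $\mathcal G_j\setminus\mathcal N$. By
$(*)$, the bound \eqref{eq:lip} holds. The set $q\times J$ consists of
$\ell_j/\ell_{j+1}$ cells of generation $j+1$. By \eqref{eq:unbal}, the
unbalanced ones have total mass at most
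\[
 C\,\frac{\ell_{j+1}}{\ell_j}\,m(7q\times J).
\]
The sets $7q\times J$ lie in $U'\times I$ and have bounded overlap.
Summing, and using \eqref{eq:marg}, we get
\begin{equation}\label{eq:step}
 m\bigl(\mathcal G_j\setminus(\mathcal G_{j+1}\cup\mathcal N)\bigr)
 \leq C\ell_0\bigl(2^{-j-j_0}+2^{-\gamma k_{j+1}/2}\bigr).
\end{equation}

\emph{Conclusion.}
Put $\mathcal G=\bigcap_j\mathcal G_j\setminus\mathcal N$. By
\eqref{eq:N}, \eqref{eq:base} and \eqref{eq:step},
\[
 m\bigl((U\times I)\setminus\mathcal G\bigr)
 \leq C\ell_0\bigl(2^{-j_0}+1/k_0\bigr).
\]
Let $(z,v)\in\mathcal G$ and $k_j\leq k\leq k_{j+1}$. By $(*)$ and
\eqref{eq:dens},
\[
 \mu\bigl(B_{C2^{-k}}(z)\bigr)\geq
 c\,\ell_0^2\,|\det L_I|\;k^{-2}\kappa_j^{2n+2}\,2^{-kd}.
\]
Here $j\leq\log k/\log(1+\theta)$ and $\kappa_j\geq2^{-j(j+j_0)}$. For
large $k$ this gives the lower bound in \eqref{eq:main}, with $C_0$
depending only on $n$ and $\theta$.

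Let $Z$ be the set of $z\in U$ at which that lower bound fails for
arbitrarily small $r$. Summing over the intervals $I$ gives
$m(Z\times I_*)\leq C(2^{-j_0}+1/k_0)$, and hence $m(Z\times I_*)=0$.
Countably many intervals $I_*$ cover $\mathcal I$ up to a null set. By
\eqref{eq:marg}, $\mu(Z)=0$. The statements about dimension follow from
the usual covering argument.
\end{proof}

\section{Singularity in the presence of noise}\label{sec:stoch}

With noise, we mollify in $x$ and $v$ but not in $t$. Let $\av{\cdot}$
denote convolution with a product of even, smooth, compactly supported
probability densities, of width $\eps$ in $x$ and width
$\delta=\eps^{3/2}$ in $v$. Write $\delta_u$ for $\delta_{v=u}$, and put
\[
 F=\av\chi,\qquad \nu=\av{\delta_u}=-\partial_vF,\qquad M=\av m .
\]
Now $M$ is a measure in time. As in \cite[Lemma~3.1]{EKKM}, equation
\eqref{eq:kin-stoch} shows that $F$ agrees for almost every $t$ with a
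c\`adl\`ag semimartingale. This version is smooth in $(x,v)$ and
satisfies
\[
 dF=-\diver_x\av{f'\chi}\,dt+\partial_vM(dt)
 -\tfrac12\partial_v\av{G^2\delta_u}\,dt+\sum_i\av{b_i\delta_u}\,dW_i .
\]
Let $\hat F$ be the mean of its left and right limits in time, and put
$\hat\nu=-\partial_v\hat F\geq0$.

\begin{lemma}[Stochastic avoidance]\label{lem:stoch}
For $0\leq\varphi\in C_c^\infty((0,T)\times\R^d)$ and
$\psi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:stoch}
 \int\varphi\,\hat\nu\,M\longrightarrow0,\qquad
 \int\varphi\,\psi'\,(1-2\hat F)\,M\longrightarrow0
\end{equation}
in probability as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Put $B=F(1-F)$ and $e(t,x)=\int B\,dv$. The function $e$ is bounded. It
tends to zero almost everywhere, by the Lebesgue differentiation theorem.
Apply It\^o's formula to $B$, multiply by $\varphi\psi$, and integrate.
At a jump, the increment of $B$ is $1-2\hat F$ times the increment of
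$F$. So the kinetic measure contributes
\begin{equation}\label{eq:contrib}
 \int\varphi\psi(1-2\hat F)\,\partial_vM
 =-\int\varphi\psi'(1-2\hat F)M-2\int\varphi\psi\,\hat\nu M .
\end{equation}
We show that all the other contributions tend to zero in mean.

Since $|\diver_x\av{f'\chi}-f'(v)\cdot\nabla_xF|\leq C\delta/\eps$, the
time derivative and the transport term give
\[
 \int\psi B\,(\partial_t\varphi+f'\cdot\nabla_x\varphi)
 +O(\delta/\eps)\longrightarrow0 .
\]
The It\^o correction and the quadratic variation give
\[
 \int\varphi\psi\Bigl(\nu\av{G^2\delta_u}
 -\sum_i\av{b_i\delta_u}^2\Bigr)
 +\frac12\int\varphi\psi'(1-2F)\av{G^2\delta_u}.
\]
The expression in large parentheses is $\nu^2$ times the sum of the
variances of the $b_i$ under a probability measure supported within
$C\eps$ of $(x,v)$. By Assumption~\ref{ass:coeff} it lies between $0$ and
$C\eps^2\nu^2$. Since $\int\nu^2\,dv\leq C/\delta$, the first integral is
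$O(\eps^2/\delta)$.

To treat the remaining terms, let $g$ be bounded and Lipschitz in
$(x,v)$, with values in $\R$ or $\ell^2$. Then
$\av{g\delta_u}=g\nu+O(\eps)\nu$ and $(1-2F)\nu=-\partial_vB$.
Integration by parts gives, for every $\vartheta\in C_c^\infty(\R)$,
\[
 \Bigl|\int\vartheta\,(1-2F)\av{g\delta_u}\,dv\Bigr|\leq C(e+\eps).
\]
With $g=G^2$ and $\vartheta=\psi'$, this shows that the second integral
above tends to zero. With $g=(b_i)_i$ and $\vartheta=\psi$, it shows by
It\^o's isometry that the martingale term tends to zero.

Thus \eqref{eq:contrib} tends to zero. Choosing $\psi=1$ near $[-R,R]$
gives the first limit in \eqref{eq:stoch}. The second limit then follows
for every $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Choose a sequence $\eps\downarrow0$ along which \eqref{eq:stoch} holds
almost surely for countable dense families of $\varphi$ and $\psi$. Fix
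a realization for which this is true.

The second limit says that $(1-2\hat F)M\to0$ weakly as measures. Moving
the convolution off $m$, we see that the bounded functions
$1-2\av{\hat F}$ tend to zero weakly in $L^2_{\mathrm{loc}}(m)$. Let $Z$
be a Borel set of full Lebesgue measure such that, for $(t,x)\in Z$, the
point $x$ is a Lebesgue point of $u(t,\cdot)$ and
$\hat F(t)=\av{\chi(t)}$ along the sequence. For $(t,x)\in Z$ and
$v\neq u(t,x)$ we have
\[
 1-2\av{\hat F}(t,x,v)\longrightarrow\operatorname{sgn}(v-u(t,x)).
\]
Comparing the two limits shows that the restriction of $m$ to
$Z\times\R$ is carried by the graph of $u$.

Suppose that $\mu$ is not singular. Then $\mu\geq c\1_{Z'}\,dt\,dx$ for
some $c>0$ and some bounded set $Z'\subset Z$ of positive measure. Hence
$m\geq c\1_{Z'}\delta_u\,dt\,dx$. With $w=\av{\1_{Z'}\delta_u}$ we get
$M\geq cw\,dt$, and $\hat\nu\geq w$ for almost every $t$. By the
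Cauchy--Schwarz inequality,
\[
 \int\varphi\,\hat\nu M\geq c\int\varphi w^2
 \geq c_\varphi\Bigl(\int\varphi w\Bigr)^2
 \longrightarrow c_\varphi\Bigl(\int_{Z'}\varphi\Bigr)^2 .
\]
The limit is positive for a suitable $\varphi$. This contradicts the
first limit in \eqref{eq:stoch}.
\end{proof}

\section{A nondegenerate flux with nested cells}\label{sec:flux}

The last two sections prove Theorem~\ref{thm:sharp}, and their notation
is independent of what precedes. The idea is to fold a planar shock into
steep teeth. On the rising side of each tooth, the shock is then split
into many weaker parallel shocks, and the procedure is repeated. The flux
is designed so that almost no dissipation is lost at each step.

\subsection{Parameters and definition}

Let $S=0$ on $(-\infty,0]$ and $S=1$ on $[1,\infty)$. On $(0,1)$, let
$S'(\sigma)$ be a multiple of $e^{-1/(\sigma(1-\sigma))}$ in case (i),
and a multiple of $\sigma^p(1-\sigma)^p$ in case (ii), normalized so that
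$S$ is continuous. Thus $S(1/2)=1/2$. Put $P_k=4+k$ in case (i). In case
(ii), put $P_k=P$ with $P\geq3p+4$ and $8800/P<3-s$. Constants $C$ depend
only on $S$. For a large integer $\lambda_0$, set
\[
 \lambda_k=\lambda_0^{20^k},\quad \Lambda_k=\lambda_k^{P_k},\quad
 \eps_k=\Lambda_{k+1}^{-2},\quad c_k=\lambda_k^{-15},\quad
 H_k=\lambda_k^{-11}.
\]
Starting from $\ell_0=1$ and $\rho_0=\lambda_0^{-2}$, define
\[
 L_k=\ell_k-4\rho_k,\qquad \rho_{k+1}=L_k/\lambda_{k+1}^2,\qquad
 \ell_{k+1}=(L_k-2\rho_{k+1})/\lambda_{k+1}.
\]
Then
\begin{equation}\label{eq:lengths}
 \rho_k\geq\lambda_k^{-3},\qquad
 \lambda_{k+1}L_{k+1}\geq(1-6/\lambda_{k+1})L_k .
\end{equation}

A \emph{cell} of generation $k$ is an interval of levels of length
$\ell_k$, with a label $i\in\{1,\dots,\lambda_k\}$. Its \emph{speed} is
$\beta=c_k\eps_k\,i/\lambda_k$. It consists of two \emph{pieces} of
length $\rho_k$ at each end and a central \emph{core} of length $L_k$.
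Drop the index $k$, and let $\varsigma\in[0,\ell]$ be the distance from
the left end. With $S_1=S(\varsigma/\rho)$ and
$S_2=S(\varsigma/\rho-1)$, define for $\varsigma\leq\ell/2$
\begin{equation}\label{eq:G}
\begin{aligned}
 G_1&=\beta(\varsigma-\ell/2)(3S_1-2S_1^2)+\eps S_2(1-S_2),\\
 G_2&=2cS_1+(1-c)S_2 .
\end{aligned}
\end{equation}
Extend $G_1$ oddly and $G_2$ evenly about $\ell/2$. Then $G=(G_1,G_2)$
vanishes at both ends of the cell, and $|G_1|\leq2\eps G_2$.

In coordinates moving with velocity $(\beta,0)$, the flux $G$ becomes, up
to an additive constant,
\[
 g=G-\bigl(\beta(\varsigma-\ell/2),\,c\bigr).
\]
We call these coordinates the \emph{frame} of the cell. We have $g=(0,1)$
on the core. For $\varsigma\leq\ell/2$,
\begin{equation}\label{eq:g}
\begin{aligned}
 g_1&=\beta(\varsigma-\ell/2)(2S_1-1)(1-S_1)+\eps S_2(1-S_2),\\
 g_2&=c(2S_1-1)+(1-c)S_2 .
\end{aligned}
\end{equation}
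Let $u^-$ and $u^+$ be the levels $\varsigma=\rho/2$ and
$\varsigma=\ell-\rho/2$. Then
\begin{equation}\label{eq:legs}
 g(u^\pm)=0,\qquad |g_1|\leq2\eps g_2
 \quad\text{on $[u^-,u^+]$ outside the core}.
\end{equation}

Let $[0,1]$ be the only cell of generation $0$, with label $\lambda_0$,
and let $f^{(0)}=G$ on it. Suppose that $f^{(k-1)}$ has been defined.
Take a cell of generation $k-1$, with flux $g$ in its frame $(x,y)$. In
the coordinates
\begin{equation}\label{eq:coords}
 X=y,\qquad Y=y-\Lambda_kx,
\end{equation}
the flux is, up to a constant,
\[
 F=(g_2-1,\;g_2-\Lambda_kg_1).
\]
It equals $(0,1)$ on the core. Divide the core into an initial piece of
length $\rho_k$, cells of generation $k$ labeled $1,\dots,\lambda_k$, and
a final piece of length $\rho_k$. Redefine $F$ on these three kinds of
intervals as
\begin{equation}\label{eq:redef}
 \bigl(\eps_kS(1-S),\,1-S\bigr),\qquad G,\qquad
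 \bigl(\eps_kS(1-S),\,S\bigr),
\end{equation}
respectively, with $S$ rescaled to the piece. Doing this in every cell of
generation $k-1$ defines $f^{(k)}$.

The inverse of \eqref{eq:coords} is $T_k(X,Y)=((X-Y)/\Lambda_k,X)$. Put
$M_0=\mathrm{Id}$ and $M_k=T_1\cdots T_k$. The matrix $M_k$ maps vectors
from a frame of generation $k$ to the original coordinates. Since
$\|T_k\|\leq2$, $\|T_k^{-1}\|\leq2\Lambda_k$ and
$\|T_{k-1}T_k\|\leq3/\Lambda_{k-1}$, we have
\begin{equation}\label{eq:Mk}
 \|M_k\|\leq2^k,\qquad \|M_k^{-1}\|\leq\Lambda_k^2,\qquad
 \|M_k\|\leq2^k/\Lambda_{k-1}\quad(k\geq2).
\end{equation}

On a core of generation $k-1$, the change in $g$ is
\begin{equation}\label{eq:change}
 g-(0,1)=\bigl((1+F_1-F_2)/\Lambda_k,\;F_1\bigr).
\end{equation}
It vanishes at the ends of the core to the same order as $S$ does at $0$.
Consequently
\[
 \|f^{(k)}-f^{(k-1)}\|_{C^r}\leq C_r2^k\lambda_k^{3r}/\Lambda_k
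\]
for every $r$ in case (i), and for $r\leq p$ in case (ii). So $f^{(k)}$
converges to a flux $f$ of class $C^\infty$, respectively $C^p$, which we
extend to $\R$ in the same class.

From now on $g$ and $F$ denote the limit flux $f$ in the corresponding
coordinates. Formulas \eqref{eq:G}--\eqref{eq:legs} and \eqref{eq:redef}
remain valid on the pieces, and $F=0$ at the endpoints of the cells of
generation $k$. On a core of generation $k-1$,
\begin{equation}\label{eq:core}
\begin{gathered}
 0\leq F_2\leq1+\lambda_k^{-3},\qquad
 |F_1|\leq\lambda_k^{-2}\min\{1,F_2\},\\
 |F-(0,1)|\leq\lambda_k^{-3}\quad\text{on the cores of generation }k .
\end{gathered}
\end{equation}
On the pieces this is read off from \eqref{eq:G} and \eqref{eq:redef}. On
a core of generation $k$, it follows from \eqref{eq:change} and the first
line of \eqref{eq:core} for $k+1$. So \eqref{eq:core} holds for each
$f^{(j)}$ by downward induction on $k$, and it passes to the limit.

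\subsection{Nondegeneracy}

\begin{lemma}[Nondegeneracy of the limit flux]\label{lem:nondeg}
On $[0,1]$, the flux $f$ satisfies \eqref{eq:N0} in case \textup{(i)} and
\eqref{eq:LPT} in case \textup{(ii)}.
\end{lemma}

\begin{proof}
Let $(\tau,\xi)\in\R\times\R^2$ be a unit vector, and put
$\phi=\tau+\xi\cdot f'$. Let $K$ be the set of levels that lie in a core
of every generation. Its complement is covered by the pieces. By
\eqref{eq:lengths}, the pieces of generation at least $k$ have total
length at most $C/\lambda_k$.

\emph{The pieces.}
On a piece of generation $k$, use a unit variable $\sigma\in[0,1]$ and
put $\zeta=M_k^\top\xi$. A primitive of $\phi$ is an affine function plus
\[
 \zeta_1a_1Z(\sigma)+\zeta_2a_2S(\sigma),\qquad
 \Lambda_{k+1}^{-3}\leq|a_1|,|a_2|\leq1,
\]
where $Z=S(1-S)$ or $Z=(\sigma-\ell_k/(2\rho_k))(3S-2S^2)$.

In case (i), $Z$ and $S$ are linearly independent and vanish to infinite
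order at $0$. So $\phi$ is analytic and not identically zero inside the
piece, and its zeros there form a null set.

In case (ii), $\phi$ is a polynomial in $\sigma$ of degree at most
$4p+2$. We have $\deg Z>\deg S>1$. The leading coefficient of $Z$ is a
fixed nonzero number, and its other coefficients are $O(\lambda_k^3)$.
Comparing leading coefficients bounds first $\zeta_1$ and then $\zeta_2$
by $\Lambda_{k+1}^C\sup|\phi|$. By \eqref{eq:Mk}, a bound of the same
form holds for $\xi$, and then for $\tau$. Hence
$\sup|\phi|\geq\Lambda_{k+1}^{-C}$ on the piece. By the Remez inequality,
the set $\{|\phi|\leq\delta\}$ occupies a fraction at most
\begin{equation}\label{eq:remez}
 C\bigl(\delta\Lambda_{k+1}^{C}\bigr)^{1/(4p+2)}
\end{equation}
of the piece.

\emph{The set $K$.}
For $v\in K$ we have $f'(v)=\sum_j\beta_j(v)M_je_1$, where $\beta_j(v)$
is the speed of the cell of generation $j$ containing $v$. We claim that,
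for $k\geq1$,
\begin{equation}\label{eq:onK}
 \bigl|\{v\in K:|\phi(v)|\leq\Lambda_{k+3}^{-1}\}\bigr|\leq1/\lambda_k .
\end{equation}
If $|\xi|\leq1/4$, the set is empty, since $|f'|\leq1$ on $K$. Otherwise
use $M_{k+1}e_1=M_k(e_1/\Lambda_{k+1}+e_2)$ and \eqref{eq:Mk} to find
$j\in\{k,k+1\}$ with $|\xi\cdot M_je_1|\geq\Lambda_k^{-2}/12$.

Take two points of $K$ in the same core of generation $j-1$ but in
different cells of generation $j$. The $j$th terms of $\phi$ at these
points differ by at least $\Lambda_{j+1}^{-3}$. The earlier terms agree,
and the later terms sum to at most $\Lambda_{j+2}^{-1}$ in absolute value
at each point. So the set in \eqref{eq:onK} meets at most one of the
$\lambda_j$ cells in each core of generation $j-1$. This proves
\eqref{eq:onK}, and with it case (i).

In case (ii), fix a large $N$. Given a small $\delta$, choose $k$ with
$\Lambda_{k+1}^{-N}<\delta\leq\Lambda_k^{-N}$. Apply \eqref{eq:remez} to
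the pieces of generation less than $k$, discard the later pieces, and use
\eqref{eq:onK}. This gives
\[
 |\{|\phi|\leq\delta\}|\leq C/\lambda_k\leq C\delta^{1/(20NP)}.
 \qedhere
\]
\end{proof}

\section{Dissipation of full dimension}\label{sec:sol}

We use the classical admissibility criterion \cite{Vol}. Let a piecewise
$C^1$ function solve the equation with flux $F$ away from finitely many
Lipschitz surfaces. A jump across a stationary graph $Y=\Gamma(X)$, with
trace $u_1$ below and trace $u_2>u_1$ above, is admissible if
\begin{equation}\label{eq:adm}
 F_2-\Gamma'F_1\ \text{ attains its minimum over $[u_1,u_2]$ at both
 endpoints.}
\end{equation}
If all jumps are admissible, the function is an entropy solution. The
dissipation per unit $dt\,dX$ is the integral over $[u_1,u_2]$ of this
expression minus its minimum.

Put $D_0=1$ and $D_k=\lambda_k^{-2}(1-10/\lambda_k)$ for $k\geq1$. A
\emph{box} of generation $k$ is a set that, in the frame of a cell of
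generation $k$ and after a spatial translation, has the form
\[
 0\leq t\leq1,\qquad 0\leq x\leq D_k,\qquad |y|\leq H_k .
\]
The \emph{planar shock} in the box equals the level $u^-$ of that cell
for $y<0$, and $u^+$ for $y>0$.

\begin{proposition}[Splitting a shock]\label{prop:split}
The planar shock in a box of generation $k-1$ can be modified, away from
the lateral boundary, to an entropy solution with values in the same
cell and the following property. The box contains disjoint boxes of
generation $k$, on each of which the solution is the planar shock. Their
number depends only on $k$ and is at least
\begin{equation}\label{eq:count}
 (1-4/\lambda_k)\,\lambda_k^3\Lambda_kD_{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
Drop the index $k$, and mark the quantities of generation $k-1$ with a
star. Put $h=\lambda^{-2}$ and $w=\lambda^{-10}$. We shall use
\[
 c_*,\,\rho_*,\,H_*,\,D_*\geq\lambda^{-1},\qquad
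 c_*/\rho_*\leq H_*/\lambda_*,\qquad \eps_*=\Lambda^{-2}.
\]

\emph{Step 1: teeth.}
Inside $[D_*/\lambda,D_*-D_*/\lambda]$, replace the line $y=0$ by as many
consecutive stationary teeth as possible. Each tooth rises to height $h$
with slope $\Lambda$ and then falls with slope $-\lambda\Lambda$. Its
width is $h(1+1/\lambda)/\Lambda$, so there are at least
$(1-4/\lambda)\Lambda D_*/h$ teeth.

All three slopes are admissible. Outside the core this follows from
\eqref{eq:legs}. On the core, the expression in \eqref{eq:adm} equals
\[
 1+F_1,\qquad F_2,\qquad (1+\lambda)(1+F_1)-\lambda F_2
\]
for the slopes $0$, $\Lambda$ and $-\lambda\Lambda$, respectively. These
functions are nonnegative by \eqref{eq:core}.

\emph{Step 2: opening the rising sides.}
Center the coordinates \eqref{eq:coords} at the foot of a rising side.
This side becomes $\{Y=0,\ 0<X<h\}$. The strip of points with the same
$x$-coordinates becomes $\{0<X-Y<h\}$. All further changes take place in
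this strip.

Choose a smooth $\varphi$ with values in $[0,1]$ that is positive exactly
on $(h/\lambda,h-h/\lambda)$, equals $1$ on
$[2h/\lambda,h-2h/\lambda]$, and satisfies
$|\varphi^{(r)}|\leq C\lambda^{3r}$ for $r=1,2$. For
$0\leq i\leq\lambda+1$, put $\Gamma_i=-(\lambda+1-i)w\varphi$. Then
\[
 |\Gamma_i|\leq2\lambda^{-9},\qquad |\Gamma_i'|\leq C\lambda^{-6},\qquad
 |\Gamma_i''|\leq C\lambda^{-3}.
\]
Let $v_0<\dots<v_\lambda$ be the endpoints of the cells of generation $k$
in the core. Set $u=v_i$ between the graphs of $\Gamma_i$ and
$\Gamma_{i+1}$, and keep $u=u^+$ above $\Gamma_{\lambda+1}=0$. The jumps
across $\Gamma_1,\dots,\Gamma_\lambda$ satisfy \eqref{eq:adm}, because
$F(v_i)=0$ and $|F_1|\leq F_2$ on the core. So does the jump across
$\Gamma_{\lambda+1}$, because $F_2\geq0$ on $[u^-,u^+]$ and
$F_2(u^+)=0$.

\emph{Step 3: the wave below $\Gamma_0$.}
The jump across $\Gamma_0$ requires a small change of the lower state. On
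the interval $I^-=[u^--\rho_*/4,\,u^-+\rho_*/4]$, formula \eqref{eq:g}
gives
\[
 -2\leq F_1\leq-\tfrac12,\quad
 F_2'\asymp-(F_2/F_1)'\asymp\frac{c_*}{\rho_*},\quad
 |F'|\leq\frac{Cc_*}{\rho_*},\quad |F''|\leq\frac{Cc_*}{\rho_*^2}.
\]
Let $\zeta$ be a fixed cutoff equal to $1$ on $[0,1]$ and supported in
$[-1,2]$. Since $F_2(u^-)=0$ and $|\Gamma_0'|\ll c_*$, the equation
\[
 F_2(\bar u)/F_1(\bar u)=\zeta(\tau)\Gamma_0'(X)
\]
defines a smooth function $\bar u(\tau,X)\in I^-$. It satisfies
$|\bar u-u^-|+|\nabla\bar u|\leq C\lambda^{-3}\rho_*/c_*$. For
$t\in[0,1]$, consider the characteristic map
\[
 \Phi_t(\tau,X)=(X,\Gamma_0(X))+(t-\tau)F'(\bar u(\tau,X)).
\]
Its differential is within $C\lambda^{-2}$ of that of the affine map
$(X,0)+(t-\tau)F'(u^-)$. The inverse of the latter differential has norm
at most $C\lambda$. Hence $\Phi_t$ is a diffeomorphism of $\R^2$, and
$V^-(t,\Phi_t(\tau,X))=\bar u(\tau,X)$ defines a classical solution.
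Taking $\tau=t$ shows that its trace on $\Gamma_0$ is $\bar u(t,X)$.

Where $\bar u\neq u^-$, we have $|t-\tau|\leq2$ and
$h/\lambda\leq X\leq h-h/\lambda$. Also
$|F_1'-F_2'|=\Lambda|g_1'|\leq\lambda^{-4}$ and
$|F_1'|\leq CH_*/\lambda_*$ on $I^-$. Therefore $V^--u^-$ is supported
inside the strip and in $\{|y|\leq H_*/2\}$. Set $u=V^-$ below
$\Gamma_0$.

The function $F_2-\Gamma_0'F_1$ vanishes at $\bar u$ and at $v_0$. We
check that it is nonnegative in between. On $I^-$ this follows from the
monotonicity of $F_2/F_1$ and the sign of $F_1$. Between $I^-$ and the
core we have $F_2\geq g_2/2\geq c_*/C$ and $|F_1|\leq1$. On the initial
piece of the core we have $|F_1|\leq F_2$. Thus this jump is admissible
too.

\emph{Step 4: the new boxes.}
Fix $1\leq i\leq\lambda$ and put $Z=Y-\Gamma_i(X)$. For
$2h/\lambda\leq X\leq h-2h/\lambda$, the graph of $\Gamma_i$ is flat.
There $u=v_{i-1}$ for $-w<Z<0$, and $u=v_i$ for $0<Z<w$. Choose a smooth
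$\psi(X,Z)$ with values in $[0,1]$ and $|\nabla\psi|\leq C/w$, such that
\[
\begin{aligned}
 \supp\psi&\subset\{3h/\lambda\leq X\leq h-3h/\lambda,\ |Z|\leq w/4\},\\
 \psi&=1\ \text{ on }\{4h/\lambda\leq X\leq h-4h/\lambda,\ |Z|\leq w/8\}.
\end{aligned}
\]
Let $V$ solve the equation with initial value $v_{i-1}+\rho\psi/2$. On
its range,
\[
 |F'|\leq Cc/\rho\leq C\lambda^{-12},\qquad
 |F''|\,\rho\,\|\nabla\psi\|_\infty\leq Cc/(\rho w)\leq C\lambda^{-2}.
\]
So $V$ is classical for $0\leq t\leq1$, and its characteristics move by
at most $C\lambda^{-12}$. Since $G_1$ is odd and $G_2$ is even about the
midpoint of the cell, the function
\[
 V^+(t,X,Z)=v_{i-1}+v_i-V(t,X,-Z)
\]
is also a classical solution. In the region under consideration, set
$u=V$ for $-w/2<Z<0$ and $u=V^+$ for $0<Z<w/2$. Near the boundary of this
region $u$ is unchanged.

The traces on $Z=0$ are $v_{i-1}+\varsigma$ and $v_i-\varsigma$, with
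$0\leq\varsigma\leq\rho/2$. They satisfy \eqref{eq:adm}. Indeed, $G_2$ is
even, it is nondecreasing on the two left pieces, and $F_2\geq1/2$ on the
core of the new cell. Finally, let $\beta$ be the speed of this cell. On
the set
\[
 5h/\lambda\leq X-\beta t\leq h-5h/\lambda,\qquad |Z|\leq H,
\]
the solution takes the values $v_{i-1}+\rho/2$ and $v_i-\rho/2$ below and
above $Z=0$. This set is therefore a box of generation $k$ carrying its
planar shock. There are $\lambda$ such boxes on each tooth, which gives
\eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $u_0$ be the planar shock of generation $0$, extended to all of
$\R^2$. It is admissible because $g_2\geq0$ on $[u^-,u^+]$. Fix one box
of generation $0$. Obtain $u_k$ from $u_{k-1}$ by applying
Proposition~\ref{prop:split} in every box of generation $k-1$. Each $u_k$
is an entropy solution for the same flux $f$, and
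$|u_k-u_{k-1}|\leq\ell_{k-1}$. So $u_k$ converges uniformly to an entropy
solution $u$ with values in $[0,1]$. By \eqref{eq:kin}, the dissipation
measures $\mu_k$ converge weakly to $\mu$.

Let $N_k$ be the number of boxes of generation $k$, and put
\[
 E_k=N_kD_kL_k|\det M_k| .
\]
Since $|\det T_k|=1/\Lambda_k$, the bounds \eqref{eq:lengths} and
\eqref{eq:count} give $E_k\geq(1-20/\lambda_k)E_{k-1}$. As $E_0=L_0$, we
have $E_k\geq3/4$ for all $k$ if $\lambda_0$ is large.

In each box of generation $k$, the measure $\mu_k$ is uniform on the
midplane $\{y=0\}$. Its mass is $D_k|\det M_k|\int_{u^-}^{u^+}g_2$, and
$g_2\geq1-\lambda_{k+1}^{-2}$ on the core by \eqref{eq:change} and
\eqref{eq:core}. So this mass is at least $1/(2N_k)$. Let
$\mu_k^\circ\leq\mu_k$ be the measure that is uniform on each midplane
and gives it mass exactly $1/(2N_k)$. Let $\mu_*$ be a weak limit point
of these measures. Then $\mu_*\leq\mu$, and the time marginal of $\mu_*$
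is $\frac12dt$.

It remains to prove \eqref{eq:frost}. All boxes of generation $k$ contain
equally many boxes of each later generation. Hence $\mu_*$ is carried by
their union, and gives each of them the mass $1/(2N_k)$ per unit time.
Since $E_k\geq1/2$, this is at most $\lambda_k^{11}$ times the area
$2D_kH_k|\det M_k|$ of its cross-section. The cross-sections are
disjoint and move with speed at most $1$. By \eqref{eq:Mk}, their
diameter is at most $\delta_k=2^{k+2}/\Lambda_{k-1}$. Thus, for large $k$
and $\delta_k\leq r<\delta_{k-1}$,
\[
 \mu_*(B_r(z))\leq C\lambda_k^{11}r^3 .
\]
For such $r$ we have $r\leq\Lambda_{k-2}^{-1/2}$, so that
\[
 \lambda_k^{11}=\Lambda_{k-2}^{4400/P_{k-2}}\leq r^{-8800/P_{k-2}} .
\]
The choice of $P_k$ now gives \eqref{eq:frost} in both cases. The flux is
nondegenerate by Lemma~\ref{lem:nondeg}.
\end{proof}

\begin{remark}
For $s>2$, the measure $\mu_*$ vanishes on every rectifiable surface. So
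the concentration conjecture itself fails under \eqref{eq:N0}, and under
\eqref{eq:LPT} with finite smoothness. In these examples $f''$ vanishes
on the set $K$, which has positive measure. Consequently
Lemma~\ref{lem:poly} is not available there, and a gap can break into
arbitrarily many parts in one step.
\end{remark}

\end{document}
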